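# Low-Degree Upper Bounds for Estimation from MMSE Stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Statistical physics attributes computational hardness in estimation to phase transitions. Yu and Zadik recently proved one direction of this principle: a jump of the minimum mean-squared error (MMSE) defeats all stable algorithms. The other direction, that estimation is easy until a phase transition is met, has been established only model by model.

We prove it for Gaussian additive models with an arbitrary prior. Suppose that the posterior covariance has operator norm at most $\chi(s)$ at every signal-to-noise ratio $s\le\lambda$. Then, for every target and every degree $D$,
$$\mathrm{MMSE}^{\le D}(\lambda)-\mathrm{MMSE}(\lambda)\le\frac{\lambda\,|\mathrm{MMSE}'(\lambda)|}{D+1}\,\exp\int_0^\lambda\chi(s)\,ds .$$
The inequality is dimension-free and its constant is sharp. A version that tolerates rare exceptions shows that a statistical–computational gap requires a diverging posterior covariance. For classes of priors closed under conditioning we obtain an equivalence: bounded-degree polynomials are uniformly near-optimal if and only if there is no MMSE discontinuity.

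We also prove an analogue for arbitrary discrete observations. As a by-product, we obtain the Gaussian rate of polynomial approximation, with the Gaussian constant, under every strongly log-concave measure.

## 1. Introduction

In many estimation problems the Bayes-optimal error appears to be out of reach of efficient algorithms. The standard evidence is a lower bound on the *low-degree MMSE*, the least error attained by a polynomial of given degree [SW22]. Statistical physics offers an explanation with two parts [ZK16]. A first-order phase transition should create hardness. Conversely, estimation should be easy if one can move from pure noise to the given signal strength without meeting a transition.

Yu and Zadik [YZ26] gave a general form of the first part. In any estimation problem, a noise-stable algorithm does little better than the Bayes estimator run on a noisier input, so it fails wherever the MMSE jumps. They deduced low-degree lower bounds in several models by proving that polynomials are stable there. Other lower bounds come from the Franz–Parisi potential [TWZ26].

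Much less is known about the second part. Upper bounds on the low-degree MMSE are usually proved by approximating a specific algorithm. The most complete results concern the spiked Wigner model with i.i.d. prior, where polynomials match approximate message passing [MW22, Li26, FJSW26]. For a general prior there is no algorithm to approximate, and the prior may not even have a short description. Nor is there a Fourier basis, which is what turns stability into low degree under a product measure.

Indeed, the most direct converse to [YZ26] is false. In Section 3.5 we exhibit a prior with a continuous limiting MMSE curve for which polynomials are suboptimal at every signal strength. The purpose of this paper is to find the right stability hypothesis and prove the converse under it.

### 1.1 Contributions

Let $X\in\mathbb R^N$ have a compactly supported law $\mu$. Let the *target* $\theta$ be any square-integrable random vector jointly distributed with $X$. With $B$ an independent standard Brownian motion, put
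$$Y_s=sX+B_s .$$
Observing $Y_\lambda$ is equivalent to observing $\sqrt\lambda X+Z$ with $Z\sim N(0,I)$. We write $|\cdot|$ for the Euclidean or Frobenius norm and $\operatorname{Var}\theta=\mathbb E|\theta-\mathbb E\theta|^2$. Define
$$\mathrm{MMSE}(\lambda)=\mathbb E\big|\theta-\mathbb E[\theta\mid Y_\lambda]\big|^2,\qquad \mathrm{MMSE}^{\le D}(\lambda)=\inf_{\deg q\le D}\mathbb E|\theta-q(Y_\lambda)|^2 .$$

**Definition 1.1 (Susceptibility).** Let $C_s=\operatorname{Cov}(X\mid Y_s)$. The *susceptibility* at signal strength $s$ is $\|C_s\|_{\rm op}$.

Divergence of the susceptibility is the usual signature of a phase transition. The susceptibility also measures the stability of the MMSE, because
$$-\mathrm{MMSE}'(s)=\mathbb E|\operatorname{Cov}(\theta,X\mid Y_s)|^2\le\mathbb E\big[\|C_s\|_{\rm op}\operatorname{Var}(\theta\mid Y_s)\big].\tag{1}$$
Given $Y_s$, equality holds for the projection of $X$ on a top eigenvector of $C_s$. So the susceptibility is the largest relative rate at which the conditional MMSE of any target falls.

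**MMSE stability implies low-degree optimality.**

**Theorem 1.2 (Informal).** *If the susceptibility is bounded with very high probability at every signal strength in $[0,\lambda]$, then polynomials of degree $O(1/\varepsilon)$ come within $\varepsilon\operatorname{Var}\theta$ of $\mathrm{MMSE}(\lambda)$, whatever the prior, the target and the dimension.*

Such polynomials can be evaluated, and learned from examples, in polynomial time. The theorem therefore rules out a statistical–computational gap unconditionally. We also show that the hypothesis is necessary for classes of priors closed under conditioning (Theorem 2.4), and we treat discrete observations with an arbitrary law (Theorem 2.5).

**Applications.** The results cover linear inverse problems with any design and any strongly log-concave prior, planted bases of any matroid, and ferromagnetic Ising priors exactly up to the critical temperature. They also show that, before a phase transition, every stable algorithm is close to a low-degree polynomial.

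**Method and related work.** Let $g$ be the part of the Bayes estimator orthogonal to all polynomials of degree at most $D$, and let $\Phi(s)=\mathbb E|\mathbb E[g\mid Y_s]|^2$. Orthogonality makes $\Phi$ vanish to order $D+1$ at $s=0$. The local exponent $s\Phi'/\Phi$ can then decay no faster than the susceptibility permits. Hence $g$ is very sensitive to noise at $s=\lambda$, and it can only be a small part of a stable function.

This exponent is a frequency function in the sense of Almgren and Poon [Poo96]. The path $(Y_s)$ is Eldan's stochastic localization [Eld13]. The differential identity we use is essentially that of Klartag and Putterman [KP23], who proved monotonicity of Rayleigh quotients and eigenvalues for log-concave measures. The case $D=0$ of our inequality is the known localization bound on the Poincaré constant [CE22, BBD24]. The discrete argument starts from the local-to-global inequality of [KO20, AL20]. What we add is the link between orthogonality to polynomials and the initial frequency, which turns these spectral estimates into approximation theorems.

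**Scope.** We make no claim about easy phases lying beyond a transition. In the spiked Wigner model we verify the hypothesis only for small constant signal strength.

## 2. Main Results: MMSE stability implies low-degree optimality

**Theorem 2.1.** *Let $\chi$ be bounded and measurable, and suppose that $\|C_s\|_{\rm op}\le\chi(s)$ almost surely for each $s\in[0,\lambda]$. Put $\Gamma=\exp\int_0^\lambda\chi$. Then, for every target and every $D\ge0$,*
$$\mathrm{MMSE}^{\le D}(\lambda)-\mathrm{MMSE}(\lambda)\le\frac{\lambda\Gamma}{D+1}\,|\mathrm{MMSE}'(\lambda)|\le\frac{\lambda\chi(\lambda)\Gamma}{D+1}\,\mathrm{MMSE}(\lambda).$$

The size of the support plays no role. In the limiting case $X\sim N(0,1)$ we have $\chi(s)=1/(1+s)$. If $\theta$ is the normalized Hermite polynomial of degree $D+1$ in $X$, both sides of the first inequality equal $(\lambda/(1+\lambda))^{D+1}$.

In planted models, rare observations can have large susceptibility far from any transition. The next result allows for them.

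**Theorem 2.2.** *Suppose that $|X|\le R$, $|\theta|\le1$, and $\mathbb P(\|C_s\|_{\rm op}>K)\le\delta$ for each $s\in[0,\lambda]$. Then*
$$\mathrm{MMSE}^{\le D}(\lambda)\le\Big(1+\frac{K\lambda e^{K\lambda+1}}{D+1}\Big)\mathrm{MMSE}(\lambda)+c(1+R)^c\delta^{1/4},$$
*where $c$ depends only on $D$, $K$ and $\lambda$.*

**Corollary 2.3 (No gap without a transition).** *Fix $K,\lambda,\varepsilon>0$. Consider problems indexed by $n$ with $|\theta|\le1$, in which $N$, $R$ and $\dim\theta$ are $n^{O(1)}$. Suppose that*
$$\sup_{s\le\lambda}\mathbb P(\|C_s\|_{\rm op}>K)=n^{-\omega(1)}.$$
*Then, for large $n$, a polynomial of degree $O_{K,\lambda}(1/\varepsilon)$ has error at most $\mathrm{MMSE}(\lambda)+\varepsilon$. An estimator with this expected error can be computed from polynomially many independent copies of $(\theta,Y_\lambda)$, in polynomially many arithmetic operations, without knowing the prior.*

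*Proof.* The first claim follows from Theorem 2.2. For the second, fit each coordinate of $\theta$ by least squares and clip to $[-1,1]$. By [GKKW02, Theorem 11.3], clipped least squares over a $k$-dimensional space, with $m$ samples and responses in $[-1,1]$, has expected excess risk at most $8$ times the best excess risk in the space plus $O(k\log m/m)$. Here $k\le(N+1)^D$. ∎

We next show that the hypothesis is necessary in a uniform sense. The *tilts* of $\mu$ are the measures
$$\mu_{s,y}(dx)\propto e^{\langle y,x\rangle-s|x|^2/2}\mu(dx),\qquad s\ge0,\ y\in\mathbb R^N .$$
For $s>0$, this is the posterior given $Y_s=y$.

**Theorem 2.4 (Dichotomy).** *Let $\mathcal P$ be a class of compactly supported priors, of arbitrary dimensions, that contains all tilts of its members. Let $K=\sup_{\mu\in\mathcal P}\|\operatorname{Cov}\mu\|_{\rm op}$.*

*(a) If $K<\infty$, then for every prior in $\mathcal P$, every target, and all $\lambda$ and $D$,*
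$$|\mathrm{MMSE}'(\lambda)|\le K\,\mathrm{MMSE}(\lambda),\qquad \mathrm{MMSE}^{\le D}(\lambda)\le\Big(1+\frac{K\lambda e^{K\lambda}}{D+1}\Big)\mathrm{MMSE}(\lambda).$$

*(b) If $K=\infty$, then for all $\lambda,\varepsilon>0$ and all $D$, some prior in $\mathcal P$ and some target satisfy*
$$\mathrm{MMSE}(0)=1,\qquad\mathrm{MMSE}(\lambda)\le\varepsilon,\qquad\mathrm{MMSE}^{\le D}(\lambda)\ge1-\varepsilon .$$

Since $\lambda$ may be arbitrarily small, case (b) contains an all-or-nothing jump. Thus bounded-degree polynomials are uniformly near-optimal on $\mathcal P$ exactly when its normalized MMSE curves are equicontinuous on $[0,\infty)$.

Finally, let $Y=(Y_1,\dots,Y_N)$ be any random vector over a finite alphabet, and let $\theta$ be any target. Now *degree at most $D$* means a sum of functions that each depend on at most $D$ coordinates. For binary data this is the usual notion. Let $\mathrm{MMSE}_\rho$ be the MMSE after each coordinate is, independently with probability $\rho$, erased or resampled from a fixed law.

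Following [ALO20], call $Y$ *$\kappa$-spectrally independent*, for $\kappa\ge0$, if for all $S\subseteq[N]$ and all functions $\phi_i$, almost surely
$$\operatorname{Var}\Big(\sum_{i\notin S}\phi_i(Y_i)\,\Big|\,Y_S\Big)\le(1+\kappa)\sum_{i\notin S}\operatorname{Var}(\phi_i(Y_i)\mid Y_S).$$

**Theorem 2.5.** *If $Y$ is $\kappa$-spectrally independent, then for all $\rho\in(0,1]$ and all $D$,*
$$\mathrm{MMSE}^{\le D}\le\mathrm{MMSE}_\rho+5\exp\Big(-\frac{D+1}{4}\Big(\frac\rho4\Big)^{2\kappa+1}\Big)\operatorname{Var}\theta .$$

In [YZ26], $\mathrm{MMSE}_\rho$ is a lower bound for stable algorithms, up to a small error. Theorem 2.5 says that polynomials attain this bound.

## 3. Applications

### 3.1 Strongly log-concave priors

Call a probability density *strongly log-concave* if it has the form $e^{-|x|^2/2-V(x)}$ with $V:\mathbb R^n\to\mathbb R\cup\{+\infty\}$ convex. We assume neither smoothness nor bounded support.

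**Corollary 3.1.** *Let $x$ have a strongly log-concave law $\pi$.*

*(i) For every matrix $A$ and every target, estimation from $Ax+Z$ satisfies*
$$\mathrm{MMSE}^{\le D}\le\Big(1+\frac{\|A\|_{\rm op}^2}{D+1}\Big)\mathrm{MMSE}.$$

*(ii) For every Lipschitz function $h$,*
$$\inf_{\deg q\le D}\int(h-q)^2\,d\pi\le\frac1{D+1}\int|\nabla h|^2\,d\pi .$$

The proof is in Section 9. The constant in (ii) is optimal, as Hermite polynomials show in the Gaussian case. Milman's eigenvalue comparison [Mil18] gives the same inequality with the polynomials replaced by a space of eigenfunctions that depends on $\pi$. Part (ii) shows that one explicit space works for every $\pi$. This is the approximation rate that governs the regression bounds of Bizeul and Klartag [BK25]. We are not aware of an earlier dimension-free rate for general strongly log-concave measures.

### 3.2 Spin systems and planted combinatorial structures

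**Ferromagnets.** Let $\mathcal P_\beta$ consist of the nearest-neighbour ferromagnetic Ising models at inverse temperature $\beta$ on finite boxes of $\mathbb Z^d$, $d\ge2$, with arbitrary external fields. This class is closed under tilts.

By the FKG inequality and [DSS23], each covariance $\operatorname{Cov}(x_u,x_v)$ lies between $0$ and its zero-field value. Together with Griffiths' inequality, this shows that $K$ equals the infinite-volume sum $\sum_v\langle x_0x_v\rangle_\beta$ with free boundary and no field. That sum is finite exactly when $\beta<\beta_c$ [ABF87, Sim80]. So $\mathcal P_\beta$ falls in case (a) of Theorem 2.4 for $\beta<\beta_c$, and in case (b) for $\beta\ge\beta_c$.

**Matroids.** Let $X$ be the indicator of a uniform basis of any matroid. The basis generating polynomial is log-concave on the positive orthant [AOV18]. Equivalently, every tilt satisfies $\operatorname{Cov}X\preceq\operatorname{diag}(\mathbb EX)\preceq I$. Theorem 2.1 therefore applies with $\chi=1$.

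**Planted spanning tree.** In any connected host graph, observe the union of a uniform spanning tree and an independent Bernoulli edge set. The observation is determinantal with a symmetric kernel $0\preceq Q\preceq I$, and so are all its conditionings [Lyo03]. For such a law,
$$\sum_{j\ne i}|\operatorname{Cov}(Y_i,Y_j)|=\sum_{j\ne i}Q_{ij}^2\le Q_{ii}-Q_{ii}^2=\operatorname{Var}Y_i .$$
So Theorem 2.5 applies with $\kappa=1$. This contrasts with the planted shortest path, for which [YZ26] prove that low-degree polynomials fail.

### 3.3 Spiked matrices with dependent entries

Let $x\in\{\pm1\}^n$ have law proportional to $\exp(\frac12x^\top Jx+h^\top x)$, and take $X=n^{-1/2}(x_ix_j)_{i<j}$ and $\theta=x/\sqrt n$. Write $w(J)=\lambda_{\max}(J)-\lambda_{\min}(J)$.

**Corollary 3.2.** *If $w(J)+\lambda+4\sqrt\lambda\le1-2\gamma$ for a fixed $\gamma>0$, the conclusions of Corollary 2.3 hold.*

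*Proof.* View $Y_s$ as a symmetric matrix with zero diagonal. The posterior is an Ising model with interaction $J+Y_s/\sqrt n$. By the standard norm bound for Gaussian matrices, $w(J+Y_s/\sqrt n)\le1-\gamma$ with probability $1-e^{-\Omega(n)}$, uniformly in $s\le\lambda$.

On this event, [EKZ22] gives $\gamma\operatorname{Var}\varphi\le\sum_i\mathbb E\operatorname{Var}(\varphi\mid x_{-i})$ under the posterior, for all $\varphi$. Take $\varphi=\langle A,X\rangle$ with $\sum_{i<j}A_{ij}^2=1$. By Cauchy–Schwarz the $i$-th term is at most $\sum_{j\ne i}A_{ij}^2$. Hence $\|C_s\|_{\rm op}\le2/\gamma$. ∎

### 3.4 Stable algorithms have low degree

Let $y=\sqrt\lambda X+Z$ and $T_\rho y=\sqrt{1-\rho^2}\,y+\rho Z'$, with $Z'$ an independent standard Gaussian vector. As in [YZ26], an algorithm $\mathcal A$ is *$(\rho,\eta)$-stable* if $\mathbb E|\mathcal A(y)-\mathcal A(T_\rho y)|^2\le\eta\,\mathbb E|\mathcal A(y)|^2$.

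**Corollary 3.3.** *Under the hypothesis of Theorem 2.1, for every square-integrable $(\rho,\eta)$-stable $\mathcal A$ there is a polynomial $q$ of degree at most $D$ with*
$$\|\mathcal A-q\|_2\le\Big(\sqrt\eta+(1-\rho^2)^{(D+1)/(2\Gamma)}\Big)\|\mathcal A\|_2 ,$$
*where the norms are taken under the planted law.*

The proof is in Section 9.

### 3.5 One continuous MMSE curve is not enough

Let $a$ be uniform on $\{\pm1\}^n$. Let $c\in\{\pm1\}^n$ be independent of $a$ and $\lfloor\sqrt n\rfloor$-wise uniform, with entropy $H(c)=O(\sqrt n\log n)$, as given by the usual polynomial construction. Take $\theta=X=(a,a\odot c)$, where $\odot$ is the entrywise product. Let $i(s)$ and $m(s)$ be the mutual information and the MMSE for one uniform sign.

Given $c$, each sign is observed twice, so $I(X;Y_s)=n\,i(2s)+O(H(c))$. The I-MMSE formula [GSV05] and concavity of the mutual information give
$$\mathrm{MMSE}(\lambda)/2n\to m(2\lambda).$$
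This limit is continuous on $[0,\infty)$.

For $1\le D\le\sqrt n/2$, however, $X$ has the same moments of order at most $2D$ as $2n$ independent signs. These moments determine the degree-$D$ MMSE. Hence $\mathrm{MMSE}^{\le D}(\lambda)/2n\ge m(\lambda)>m(2\lambda)$ for every $\lambda>0$. The obstruction lies in the hidden variable $c$, which leaves no jump in the MMSE of $X$. This is why Definition 1.1 takes all targets into account.

## 4. Preliminaries for the Proofs

Let $\mathcal C$ be the class of smooth maps from $\mathbb R^N$ to a Euclidean space whose derivatives of every order grow at most polynomially. For $h\in\mathcal C$ and $0\le s\le\lambda$, define
$$h_s(y)=\mathbb E[h(Y_\lambda)\mid Y_s=y]=\int\mathbb E\,h\big(y+(\lambda-s)x+B_{\lambda-s}\big)\,\mu_{s,y}(dx),\qquad \Phi_h(s)=\mathbb E|h_s|^2 .\tag{2}$$
Inside an expectation, a function with subscript $s$ is evaluated at $Y_s$. Formulas written for scalar $h$ extend to vector-valued $h$ by summing over coordinates.

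Since $\mu$ has compact support, $h_s(y)$ is smooth in $(s,y)$, with derivatives of polynomial growth uniformly in $s$. Also $Y_s$ has Gaussian tails. These two facts justify all differentiations and integrations by parts below.

Let $m_s(y)$ be the mean of $\mu_{s,y}$, and let $p_s$ be the density of $Y_s$. Direct differentiation gives
$$\nabla m_s=C_s,\qquad-\nabla^2\log p_s=s^{-1}I-C_s .\tag{3}$$
By the innovations theorem, $Y$ is a diffusion with $dY_s=m_s(Y_s)\,ds+dW_s$ for a Brownian motion $W$. We also use the operator $L_s=\Delta+\nabla\log p_s\cdot\nabla$, which satisfies $\mathbb E[u\,L_sv]=-\mathbb E\langle\nabla u,\nabla v\rangle$.

**Lemma 4.1.** *For $f,h\in\mathcal C$ and $0<s\le\lambda$,*
$$\frac d{ds}\mathbb E[f_sh_s]=\mathbb E\langle\nabla f_s,\nabla h_s\rangle=-\mathbb E[h_s\,L_sf_s],\tag{4}$$
$$\Phi_h''=\mathbb E|L_sh_s|^2-s^{-1}\Phi_h'-\mathbb E\langle\nabla h_s,C_s\nabla h_s\rangle .\tag{5}$$

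*Proof.* Let $\mathcal G=\partial_s+m_s\cdot\nabla+\frac12\Delta$, so that $\frac d{ds}\mathbb E\psi_s=\mathbb E\,\mathcal G\psi_s$. Both $f_s(Y_s)$ and $h_s(Y_s)$ are martingales, so $\mathcal Gf_s=\mathcal Gh_s=0$. Hence $\mathcal G(f_sh_s)=\langle\nabla f_s,\nabla h_s\rangle$, which gives (4).

Differentiating $\mathcal Gh_s=0$ in $y$ gives $\mathcal G\nabla h_s=-C_s\nabla h_s$. Since $\Phi_h'=\mathbb E|\nabla h_s|^2$, we obtain
$$\Phi_h''=\mathbb E|\nabla^2h_s|^2-2\,\mathbb E\langle\nabla h_s,C_s\nabla h_s\rangle .$$
Next, $\nabla L_su=L_s\nabla u+(\nabla^2\log p_s)\nabla u$. Integrating by parts and using (3) gives Bochner's identity
$$\mathbb E|L_sh_s|^2=\mathbb E|\nabla^2h_s|^2+\mathbb E\langle\nabla h_s,(s^{-1}I-C_s)\nabla h_s\rangle .$$
Subtracting the two displays proves (5). ∎

If $\theta$ is bounded, then $f(y)=\mathbb E[\theta\mid Y_\lambda=y]$ belongs to $\mathcal C$. Moreover $f_s=\mathbb E[\theta\mid Y_s]$ and $\nabla f_s=\operatorname{Cov}(\theta,X\mid Y_s)$, so (4) and Cauchy–Schwarz give (1). Because $X$ is bounded, the middle term of (1) is a quadratic form in $\theta$ that is bounded on $L^2$, uniformly in $s$. Thus (1) extends to all targets, and it suffices to prove Theorem 2.1 for bounded ones.

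We also record three standard consequences of the Hermite expansion.

**Fact 4.2.** *Let $q$ be a polynomial of degree at most $D$ with values in a Euclidean space. Fix $s>0$ and put $Q(x)=\mathbb E\,q(sx+B_s)$. The map $q\mapsto Q$ is a bijection on such polynomials. With $q$ evaluated at $sx+B_s$,*
$$\mathbb E|q|^2=\sum_{j=0}^D\frac{|\nabla^jQ(x)|^2}{j!\,s^j},\qquad s\,\mathbb E|\nabla q|^2\le D\,\mathbb E|q|^2,\qquad\mathbb E|q|^4\le9^D(\mathbb E|q|^2)^2 .$$

## 5. Proof of the key result: Theorem 2.1

Put $b=D+1$. Let $P_D$ be the orthogonal projection, in $L^2$ of the law of $Y_\lambda$, onto polynomials of degree at most $D$.

**Lemma 5.1.** *If $g\in\mathcal C$ and $P_Dg=0$, then $\Phi_g(s)=O(s^b)$ as $s\downarrow0$.*

The implicit constant depends on the prior and the dimension, but it will not enter the final bound.

*Proof.* We may take $g$ scalar. Given $Y_\lambda$, the vector $Y_s$ is Gaussian with mean $(s/\lambda)Y_\lambda$ and covariance $s(1-s/\lambda)I$. So observing $Y_s$ is equivalent to observing $aU+Z$, where
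$$U=Y_\lambda-\mathbb EY_\lambda,\qquad a^2=\frac{s}{\lambda(\lambda-s)},$$
and $Z$ is an independent standard Gaussian vector. Define $\ell_h(z)=\mathbb E[h(Y_\lambda)e^{a\langle z,U\rangle-a^2|U|^2/2}]$. Bayes' rule gives $\Phi_g(s)=\mathbb E[\ell_g(Z)^2/\ell_1(Z)]$, and Jensen's inequality gives $\ell_1\ge e^{-a^2\mathbb E|U|^2/2}$. Therefore, with primes denoting an independent copy,
$$\Phi_g(s)\le e^{a^2\mathbb E|U|^2/2}\;\mathbb E\big[g(Y_\lambda)g(Y'_\lambda)\,e^{a^2\langle U,U'\rangle}\big].$$
Expand the last exponential. The term of order $j$ is a multiple of $|\mathbb E[g(Y_\lambda)U^{\otimes j}]|^2$, which vanishes for $j\le D$. The remainder is $O(a^{2b})$ because $U$ has Gaussian tails. ∎

For a bounded measurable $\chi\ge0$, set
$$\tau(s)=s\exp\int_0^s\chi,\qquad w(s)=\exp\Big(-\int_s^\lambda\frac b\tau\Big),\qquad e_h(s)=\mathbb E\langle\nabla h_s,(C_s-\chi(s)I)\nabla h_s\rangle .$$
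Under the hypothesis of Theorem 2.1, $e_h\le0$. Since $\tau'/\tau=1/s+\chi$ almost everywhere, (5) becomes
$$(\tau\Phi_h')'=\tau\,\mathbb E|L_sh_s|^2-\tau e_h .\tag{6}$$

**Lemma 5.2.** *Let $g\in\mathcal C$ with $P_Dg=0$, and put $H=\tau\Phi_g'-b\Phi_g$. Then*
$$(H/w)'\ge-\tau e_g/w .\tag{7}$$
*If $e_g\le0$ on $(0,s_0]$, then $H\ge0$ on $(0,s_0]$.*

*Proof.* Expanding $\mathbb E|L_sg_s+(b/\tau)g_s|^2\ge0$ and using (4) gives
$$\tau\,\mathbb E|L_sg_s|^2\ge2b\Phi_g'-b^2\Phi_g/\tau .$$
By (6), $H'\ge(b/\tau)H-\tau e_g$. This is (7).

Now suppose that $e_g\le0$ on $(0,s_0]$ and that $H(s_1)<0$ for some $s_1\le s_0$. By (7), $H/w\le-c_1$ on $(0,s_1]$ for some $c_1>0$. Hence
$$(\Phi_g/w)'=\frac H{\tau w}\le-\frac{c_1}\tau\quad\text{on }(0,s_1].$$
Since $1/\tau=1/s+O(1)$, it follows that $\Phi_g/w\to\infty$ as $s\downarrow0$. The same estimate gives $w(s)\asymp s^b$. This contradicts Lemma 5.1. ∎

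**Proposition 5.3.** *Assume the hypothesis of Theorem 2.1. Every $f\in\mathcal C$ satisfies*
$$\|f-P_Df\|_2^2\le\frac{\lambda\Gamma}{D+1}\,\mathbb E|\nabla f(Y_\lambda)|^2 .\tag{8}$$
*Every square-integrable $g$ with $P_Dg=0$ satisfies*
$$\mathbb E\big|\mathbb E[g(Y_\lambda)\mid Y_s]\big|^2\le(s/\lambda)^{(D+1)/\Gamma}\|g\|_2^2,\qquad 0\le s\le\lambda .\tag{9}$$

*Proof.* Let $g=f-P_Df$ and $G=\|g\|_2^2=\mathbb E\langle f,g\rangle$. Since $\mathbb Eg=0$, integrating (4) gives $G=-\int_0^\lambda\mathbb E\langle g_s,L_sf_s\rangle\,ds$. By Cauchy–Schwarz,
$$G^2\le\Big(\int_0^\lambda\tau\,\mathbb E|L_sf_s|^2\,ds\Big)\Big(\int_0^\lambda\frac{\Phi_g}\tau\,ds\Big).\tag{10}$$
By (6), the first factor is at most $\tau(\lambda)\Phi_f'(\lambda)=\lambda\Gamma\,\mathbb E|\nabla f|^2$. By Lemma 5.2, $\Phi_g/\tau\le\Phi_g'/b$, so the second factor is at most $G/b$. This proves (8).

Lemma 5.2 also gives $\Phi_g'\ge b\Phi_g/(s\Gamma)$, which integrates to (9) for $g\in\mathcal C$. A general $g$ with $P_Dg=0$ is an $L^2$ limit of functions $h-P_Dh$ with $h$ smooth and compactly supported. ∎

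For bounded $\theta$, apply (8) to $f=\mathbb E[\theta\mid Y_\lambda]$. The left side is $\mathrm{MMSE}^{\le D}(\lambda)-\mathrm{MMSE}(\lambda)$. Together with (1), this proves Theorem 2.1. ∎

## 6. Allowing rare exceptions: Proof of Theorem 2.2

In this section, $u\lesssim v$ means $u\le c(1+R)^cv$ with $c=c(D,K,\lambda)$. Take
$$s_0=\min(\lambda,R^{-2}),\qquad\chi(s)=K+R^2\,\mathbf 1\{s\le s_0\}.$$
Then $\tau(\lambda)\le\lambda e^{K\lambda+1}$ and $\lambda/s_0\lesssim1$. Since $C_s\preceq R^2I$ always, $e_h\le0$ on $(0,s_0]$ for every $h\in\mathcal C$. Put $f=\mathbb E[\theta\mid Y_\lambda]$, $q=P_Df$, $g=f-q$ and $G=\|g\|_2^2$.

**Step 1: fourth moments.** Let $\gamma_x=N(\lambda x,\lambda I)$. Since $\|q\|_2\le1$, some $x_0$ in the support of $\mu$ has $\|q\|_{L^2(\gamma_{x_0})}\le1$. For any other $x$ in the support, expand $q(\,\cdot+\lambda(x-x_0))$ by Taylor's formula. The gradient bound in Fact 4.2 gives
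$$\|q\|_{L^2(\gamma_x)}\le\sum_{j\le D}\frac{(2R\sqrt{\lambda D})^j}{j!}\lesssim1 .$$
The last two bounds in Fact 4.2 now give $\|q\|_4+\|\nabla q\|_4\lesssim1$. Also $|f|\le1$ and $|\nabla f|\le2R$.

Differentiating (2) gives
$$\nabla h_s=\mathbb E[\nabla h(Y_\lambda)\mid Y_s]+\operatorname{Cov}(h(Y_\lambda),X\mid Y_s).$$
Thus $\mathbb E|\nabla h_s|^4\lesssim1$ for $h\in\{f,g\}$, uniformly in $s$. For these two functions,
$$e_h(s)\le R^2\,\mathbb E\big[|\nabla h_s|^2\,\mathbf 1\{\|C_s\|_{\rm op}>K\}\big]\lesssim\sqrt\delta .\tag{11}$$

**Step 2: the two factors in (10).** The derivation of (10) used no assumption on $C_s$. By (1), $\Phi_f'(\lambda)\le K\,\mathrm{MMSE}(\lambda)+R^2\delta$. So (6) and (11) bound the first factor by
$$A=K\lambda e^{K\lambda+1}\,\mathrm{MMSE}(\lambda)+\varepsilon_1,\qquad0\le\varepsilon_1\lesssim\sqrt\delta .$$

For the second factor, Lemma 5.2 gives $H\ge0$ on $(0,s_0]$. Since $\tau(s)\ge s$, we have $w(s)/w(r)\le(\lambda/s_0)^b\lesssim1$ for $s_0\le r\le s\le\lambda$. Integrating (7) from $s_0$ and using (11) gives $-H\lesssim\sqrt\delta$ on $[s_0,\lambda]$. Hence
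$$\int_0^\lambda\frac{\Phi_g}\tau=\frac Gb-\frac1b\int_0^\lambda\frac H\tau\le\frac Gb+\varepsilon_2,\qquad0\le\varepsilon_2\lesssim\sqrt\delta .$$

We obtain $G^2\le A(G/b+\varepsilon_2)$, and so $G\le A/b+\sqrt{A\varepsilon_2}$. Since $A\lesssim1$, the theorem follows. ∎

## 7. The dichotomy: Proof of Theorem 2.4

Part (a) follows from (1) and Theorem 2.1 with $\chi=K$. We prove (b).

**The prior and the target.** Choose $\mu_0\in\mathcal P$, and let $M$ be the supremum of $\|\operatorname{Cov}\|_{\rm op}$ over its tilts. Compact support makes $M$ finite. Since $K=\infty$, we can make $M$ as large as we wish, and in particular $M\ge1/\lambda$. Choose a tilt $\mu_1$ of $\mu_0$ and a unit vector $v$ with $\operatorname{Var}_{\mu_1}\langle v,X\rangle\ge M/2$.

Define $t>0$ by $e^{t^2/\lambda}=1+\varepsilon/2$. Take the prior $\mu\propto e^{-t\langle v,x\rangle}\mu_1$ and the target $\theta\propto e^{t\langle v,X\rangle}$, scaled so that $\mathbb E_\mu\theta^2=1$. Let $p=(\mathbb E_\mu\theta)^2$. With $X,X'$ independent under $\mu_1$,
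$$p^{-1}=\mathbb E_{\mu_1}e^{t\langle v,X\rangle}\;\mathbb E_{\mu_1}e^{-t\langle v,X\rangle}=\mathbb E\cosh\big(t\langle v,X-X'\rangle\big)\ge\cosh(t\sqrt M).$$
The last step uses the convexity of $u\mapsto\cosh\sqrt u$. Thus $p\le2e^{-t\sqrt M}$.

**The Bayes error is small.** The quantity $\theta\exp(t\langle v,B_\lambda\rangle/\lambda-t^2/(2\lambda))$ is a function of $Y_\lambda$. Its mean-squared error is $e^{t^2/\lambda}-1=\varepsilon/2$.

**Polynomials fail.** Put $s=1/M$. In this paragraph, norms refer to the law of $Y_s$. Every tilt of $\mu$ is a tilt of $\mu_0$. So (8), applied at signal strength $s$ with $D=0$ and $\chi=M$, gives $\operatorname{Var}h\le es\,\mathbb E|\nabla h|^2$.

Apply this to $h=|r|^2$, where $r$ is a vector-valued polynomial of degree $j$. We get
$$\|r\|_4^4\le\|r\|_2^4+4es\|r\|_4^2\|\nabla r\|_4^2,\qquad\text{hence}\qquad\|r\|_4^2\le\|r\|_2^2+4es\|\nabla r\|_4^2 .$$
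Fact 4.2 gives $s\|\nabla r\|_2^2\le j\|r\|_2^2$. By induction on $j$,
$$\|r\|_4^2\le12^jj!\,\|r\|_2^2 .\tag{12}$$

Now let $q$ have degree at most $D$ and satisfy $\mathbb Eq(Y_\lambda)^2=1$. By Fact 4.2, there is a polynomial $r$ of degree at most $D$ with
$$\mathbb E[r(Y_s)\mid X]=\mathbb E[q(Y_\lambda)\mid X],\qquad\mathbb E\,r(Y_s)^2\le(\lambda M)^D .$$
Also $\|\theta\|_{4/3}^2\le\|\theta\|_1\|\theta\|_2=\sqrt p$. Hölder's inequality and (12) give
$$\big(\mathbb E[\theta\,q(Y_\lambda)]\big)^2=\big(\mathbb E[\theta\,r(Y_s)]\big)^2\le(12\lambda M)^DD!\,\sqrt2\,e^{-t\sqrt M/2}.$$
This tends to $0$ as $M\to\infty$, uniformly in $q$. Therefore $\mathrm{MMSE}^{\le D}(\lambda)\to1$. Since $\operatorname{Var}\theta=1-p\to1$, rescaling $\theta$ to unit variance completes the proof. ∎

## 8. Discrete observations: Proof of Theorem 2.5

Resampled data can be generated from erased data, so it suffices to treat erasures. Put $b=D+1$ and $a=(\rho/4)^{2\kappa+1}$. We may assume $b\le N$, since otherwise every function has degree at most $D$. We may also assume $N\ge8(1+\kappa)/\rho$, since otherwise $ab/4\le1/2$ and the claim is trivial.

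Center $\theta$ and let $f=\mathbb E[\theta\mid Y]$. Let $g$ be the part of $f$ orthogonal to all functions of degree at most $D$, and put $G=\mathbb E|g|^2$. Write $g_S=\mathbb E[g\mid Y_S]$, and let $\Phi_k$ be the average of $\mathbb E|g_S|^2$ over sets of size $k$. Then $\Phi_k$ is nondecreasing, $\Phi_D=0$ and $\Phi_N=G$. Assume $G>0$.

**A three-term inequality.** Fix $1\le k<N$. Let $T$ be a uniform set of size $k+1$, and put $v_T=\frac1{k+1}\sum_{i\in T}g_{T\setminus i}$. Then
$$\mathbb E\langle g_T,v_T\rangle=\Phi_k,\qquad\mathbb E|v_T|^2=\frac{\Phi_k}{k+1}+\frac k{k+1}\,\mathbb E\langle g_{S\cup i},g_{S\cup j}\rangle ,$$
where $S$ is uniform of size $k-1$ and $i\ne j$ are uniform outside $S$.

Given $Y_S$, the increment $g_{S\cup i}-g_S$ is a centered function of $Y_i$. Spectral independence therefore yields
$$\mathbb E\langle g_{S\cup i},g_{S\cup j}\rangle\le\Phi_{k-1}+\frac\kappa{N-k}(\Phi_k-\Phi_{k-1}).$$
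Cauchy–Schwarz applied to $g_T$ and $v_T$ now gives
$$\Phi_k^2\le\Phi_{k+1}\Big[\Phi_k-\frac k{k+1}\Big(1-\frac\kappa{N-k}\Big)(\Phi_k-\Phi_{k-1})\Big].$$
When $\Phi_k>0$, define $F_k=k(1-\Phi_{k-1}/\Phi_k)$. The last display says that
$$F_{k+1}\ge\Big(1-\frac\kappa{N-k}\Big)F_k .\tag{13}$$
At the first index with $\Phi_k>0$, we have $F_k=k\ge b$.

**Decay under erasures.** Let $k_1=\lfloor(1-\rho/2)N\rfloor$ and $k_2=\lfloor(1-\rho/4)N\rfloor$. For $1\le j<k_2$ we have $\kappa/(N-j)\le1/2$, and $\sum_{1\le j<k_2}1/(N-j)\le\log(4/\rho)$. Since $1-x\ge e^{-2x}$ on $[0,1/2]$, (13) gives
$$F_k\ge b(\rho/4)^{2\kappa}\qquad\text{whenever }k\le k_2\text{ and }\Phi_k>0 .$$
Thus $\Phi_{k-1}\le\Phi_k\exp(-b(\rho/4)^{2\kappa}/N)$ for $1\le k\le k_2$. As $k_2-k_1\ge\rho N/8$, we obtain $\Phi_{k_1}\le e^{-ab/2}G$.

Now let $S$ be the random set of coordinates that are not erased. By Chernoff's bound, $\mathbb P(|S|>k_1)\le e^{-\rho N/8}\le e^{-ab/2}$. Hence
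$$\mathbb E|g_S|^2\le\epsilon G,\qquad\epsilon=\min(1,2e^{-ab/2}).$$

**Conclusion.** Put $f_S=\mathbb E[f\mid Y_S]$ and $\Delta=\mathbb E|f-f_S|^2=\mathrm{MMSE}_\rho-\mathrm{MMSE}$. Then
$$G=\mathbb E\langle g,f-f_S\rangle+\mathbb E\langle g_S,f_S\rangle\le\sqrt{G\Delta}+\sqrt{\epsilon G\operatorname{Var}\theta}.$$
Since $\Delta\le\operatorname{Var}\theta$, it follows that
$$G\le\Delta+3\sqrt\epsilon\operatorname{Var}\theta\le\Delta+5e^{-ab/4}\operatorname{Var}\theta .$$
As $G=\mathrm{MMSE}^{\le D}-\mathrm{MMSE}$, this is the theorem. ∎

## 9. Deferred proofs for the applications

*Proof of Corollary 3.1.* First suppose that $\pi$ has compact support.

For (i), take $X=Ax$, $\lambda=1$ and $a=\|A\|_{\rm op}^2$. The Brascamp–Lieb inequality gives $\operatorname{Cov}(x\mid Y_s)\preceq(I+sA^\top A)^{-1}$. So we may take $\chi(s)=a/(1+sa)$. Then $\Gamma=1+a$ and $\chi(1)\Gamma=a$, and Theorem 2.1 gives the claim.

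For (ii), take $X=x$ and $\chi(s)=1/(1+s)$. Let $h$ be smooth and compactly supported, and apply (8) to $f(y)=h(y/\lambda)$. This proves (ii) for the law of $x+Z/\sqrt\lambda$, with constant $(1+1/\lambda)/(D+1)$. The distance to the polynomials is a continuous function of finitely many expectations wherever the Gram matrix of the monomials is nonsingular, which is the case for any law with a density. We may therefore let $\lambda\to\infty$.

For general $\pi$, condition on $|x|\le R$, which preserves strong log-concavity. As $R\to\infty$, the polynomial errors converge by the same continuity. In (i), the conditioned MMSE is at most $\mathrm{MMSE}/\pi(|x|\le R)$. Finally, (ii) extends to Lipschitz $h$ by cutoff and mollification. ∎

*Proof of Corollary 3.3.* Put $s=(1-\rho^2)\lambda$. For $\rho<1$, the pair $(y,T_\rho y)$ has the law of $(Y_\lambda/\sqrt\lambda,\,Y_s/\sqrt s)$. For $\rho=1$, $T_\rho y$ is independent of $y$, and $Y_0=0$. Regard $\mathcal A$ as a function of $Y_\lambda$, and let $\mathcal A_s=\mathbb E[\mathcal A\mid Y_s]$. Conditional expectation is the best predictor, so stability gives $\|\mathcal A-\mathcal A_s\|_2\le\sqrt\eta\,\|\mathcal A\|_2$.

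Let $g=\mathcal A-P_D\mathcal A$. By (9),
$$\|g\|_2^2=\mathbb E\langle g,\mathcal A-\mathcal A_s\rangle+\mathbb E\big\langle\mathbb E[g\mid Y_s],\mathcal A_s\big\rangle\le\Big(\sqrt\eta+(s/\lambda)^{(D+1)/(2\Gamma)}\Big)\|g\|_2\|\mathcal A\|_2 .$$
Take $q=P_D\mathcal A$. ∎

## References

- [ABF87] M. Aizenman, D. Barsky, R. Fernández. The phase transition in a general class of Ising-type models is sharp. *J. Stat. Phys.*, 1987.
- [AL20] V. L. Alev, L. C. Lau. Improved analysis of higher order random walks and applications. *STOC*, 2020.
- [ALO20] N. Anari, K. Liu, S. Oveis Gharan. Spectral independence in high-dimensional expanders and applications to the hardcore model. *FOCS*, 2020.
- [AOV18] N. Anari, S. Oveis Gharan, C. Vinzant. Log-concave polynomials, entropy, and a deterministic approximation algorithm for counting bases of matroids. *FOCS*, 2018.
- [BBD24] R. Bauerschmidt, T. Bodineau, B. Dagallier. Stochastic dynamics and the Polchinski equation: an introduction. *Probab. Surveys*, 2024.
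- [BK25] P. Bizeul, B. Klartag. Entropy and learning of Lipschitz functions under log-concave measures. Preprint, 2025.
- [CE22] Y. Chen, R. Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. *FOCS*, 2022.
- [DSS23] J. Ding, J. Song, R. Sun. A new correlation inequality for Ising models with external fields. *Probab. Theory Related Fields*, 2023.
- [EKZ22] R. Eldan, F. Koehler, O. Zeitouni. A spectral condition for spectral gap: fast mixing in high-temperature Ising models. *Probab. Theory Related Fields*, 2022.
- [Eld13] R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. *Geom. Funct. Anal.*, 2013.
- [FJSW26] D. Fu, C. Jones, Y. Sohn, A. S. Wein. Degree-$o(n)$ optimality of approximate message passing. arXiv:2611.35830.
- [GKKW02] L. Györfi, M. Kohler, A. Krzyżak, H. Walk. *A Distribution-Free Theory of Nonparametric Regression*. Springer, 2002.
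- [GSV05] D. Guo, S. Shamai, S. Verdú. Mutual information and minimum mean-square error in Gaussian channels. *IEEE Trans. Inform. Theory*, 2005.
- [KO20] T. Kaufman, I. Oppenheim. High order random walks: beyond spectral gap. *Combinatorica*, 2020.
- [KP23] B. Klartag, E. Putterman. Spectral monotonicity under Gaussian convolution. *Ann. Fac. Sci. Toulouse Math.*, 2023.
- [Li26] Z. Li. Almost sharp equivalence between approximate message passing and low-degree polynomials. arXiv:2609.06988.
- [Lyo03] R. Lyons. Determinantal probability measures. *Publ. Math. IHÉS*, 2003.
- [Mil18] E. Milman. Spectral estimates, contractions and hypercontractivity. *J. Spectr. Theory*, 2018.
- [MW22] A. Montanari, A. S. Wein. Equivalence of approximate message passing and low-degree polynomials in rank-one matrix estimation. arXiv:2212.06996.
- [Poo96] C.-C. Poon. Unique continuation for parabolic equations. *Comm. Partial Differential Equations*, 1996.
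- [Sim80] B. Simon. Correlation inequalities and the decay of correlations in ferromagnets. *Comm. Math. Phys.*, 1980.
- [SW22] T. Schramm, A. S. Wein. Computational barriers to estimation from low-degree polynomials. *Ann. Statist.*, 2022.
- [TWZ26] K. Tsirkas, L. Wang, I. Zadik. The monotonicity of the Franz–Parisi potential is equivalent with low-degree MMSE lower bounds. arXiv:2603.20070.
- [YZ26] X. Yu, I. Zadik. Stable algorithms lower bounds for estimation from MMSE discontinuities. arXiv:2603.22192.
- [ZK16] L. Zdeborová, F. Krzakala. Statistical physics of inference: thresholds and algorithms. *Adv. Phys.*, 2016.
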